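\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}
\allowdisplaybreaks \numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\d{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\St}{\mathbb{S}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Wild stationary and uniformly-rotating solutions]{Wild stationary and uniformly-rotating solutions for the 2D Euler equation up to the Onsager exponent}
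\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\alpha<1/3$ we construct a compactly supported stationary weak solution $\bu\in C^\alpha(\R^2)$ of the incompressible Euler equation that violates the local energy balance, which is the weak form of Bernoulli's law. This balance always holds when $\alpha>1/3$, so the Onsager exponent of stationary planar flows is exactly $1/3$. The energy defect is a measure carried by a Cantor set of stagnation points, off which the vorticity is locally bounded. It follows that every radial vortex is a $C^\alpha$ limit of non-radial uniformly rotating weak solutions with any prescribed angular velocity, which answers a question of Fan, Wang and Zhan. In place of convex integration, the proof uses a self-similar network of nearly touching vortices in mechanical equilibrium.
\end{abstract}

\maketitle

\section{Introduction}

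An ideal incompressible fluid in the plane moves according to the Euler equation
\[
\p_t\bv+\Div(\bv\otimes\bv)+\nabla P=0,\qquad \Div\bv=0 .
\]
Write $x^\perp=(x_2,-x_1)$, $\nabla^\perp=(\p_2,-\p_1)$ and $\mathcal N(x)=-\frac1{2\pi}\ln|x|$, so that a compactly supported vorticity $\omega$ induces the velocity $\nabla^\perp\mathcal N*\omega$. A continuous pair $(\bu,p)$ is a \emph{stationary weak solution} if
\begin{equation}\label{euler}
\Div(\bu\otimes\bu)+\nabla p=0,\qquad \Div\bu=0
\end{equation}
in the sense of distributions. In the plane the Coriolis force is a gradient. Hence a field $\bv$ generates a solution that rotates rigidly with angular velocity $\Omega$ exactly when the relative velocity $\bu=\bv+\Omega x^\perp$ solves \eqref{euler} for some $p$. We then call $\bv$ a \emph{uniformly rotating weak solution}.

Smooth solutions of \eqref{euler} obey Bernoulli's law: $E=p+\frac12|\bu|^2$ is constant along streamlines. Its weak form is the local energy balance
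\begin{equation}\label{bern}
\Div(E\bu)=0 .
\end{equation}
We call a stationary weak solution \emph{wild} if \eqref{bern} fails.

Regular solutions are often forced to be radial. G\'omez-Serrano, Park, Shi and Yao \cite{GPSY} proved this for patches with $\Omega\notin(0,\frac12)$, and for smooth compactly supported $\omega\ge0$ with $\Omega\le0$. Fan, Wang and Zhan \cite{FWZ} allowed $\omega$ to change sign, provided $\Omega\le\frac12\inf\omega$ or $\Omega\ge\frac12\sup\omega$. Together with Xie \cite{FWXZ} they then removed the compact support, by an argument that starts from Bernoulli's law. Without a sign condition there are non-radial compactly supported stationary flows \cite{GPS,EFR}, and these still satisfy \eqref{bern}. Turning to low regularity, the authors of \cite{FWZ} asked:

\emph{Are there non-radial wild stationary or uniformly rotating solutions near a smooth radial vortex?}

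\noindent They suggested the convex integration of Choffrut and Sz\'ekelyhidi \cite{CS}, which produces bounded stationary solutions that are close to a given flow in $H^{-1}$. Behind this question lies a sharper one, the stationary form of Onsager's problem:

\emph{How regular can a wild stationary planar flow be?}

\noindent By Constantin, E and Titi \cite{CET}, in the local form of Duchon and Robert \cite{DR}, no wild solution belongs to $C^\alpha$ with $\alpha>1/3$. For time-dependent flows this exponent is sharp. Building on the work of De Lellis and Sz\'ekelyhidi \cite{DS}, this was proved by Isett \cite{Is} in three dimensions and by Giri and Radu \cite{GR} in two. As observed in \cite{CS}, schemes of this type rely on the transport operator $\p_t+\bv\cdot\nabla$ and do not carry over to \eqref{euler}. In three dimensions, H\"older continuous stationary flows were constructed by convex integration in \cite{EPP}. In the plane, Shvydkoy \cite{Sh} sought a wild stationary flow of critical smoothness, and Luo and Shvydkoy \cite{LS} found that the homogeneous candidates carry no energy flux. We know of no published continuous planar example.

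Our first result answers the second question.

\begin{theorem}\label{thm1}
Let $0<\alpha<1/3$ and $d>1+3\alpha$. There exist a stationary weak solution $(\bu,p)$ in $\R^2$ and a totally disconnected compact set $Z$, of measure zero and of Hausdorff dimension less than $d$, with the following properties.
\begin{itemize}
\item[(i)] $\bu\in C^\alpha(\R^2)$ has compact support and vanishes on $Z$. Its vorticity is locally bounded in $\R^2\setminus Z$.
\item[(ii)] $\mu=\Div(E\bu)$ is a nonzero finite signed measure supported in $Z$.
\item[(iii)] There is an open disc in which $\mu\le0$ and $\mu\ne0$. In this disc the flow satisfies the local energy inequality and dissipates energy.
\end{itemize}
\end{theorem}

\begin{remark}
Together with \cite{CET,DR}, this shows that the threshold for \eqref{bern} is exactly $1/3$. The same holds on $\mathbb T^2$, since a rescaled copy of $\bu$ can be repeated periodically. We do not settle the endpoint $\alpha=1/3$. Stagnation points are essential to our construction, so it says nothing about flows without them, for which a related problem was posed in \cite{VZ}.
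\end{remark}

Our second result answers the question of \cite{FWZ}, with approximation in $C^\alpha$ and for every angular velocity.

\begin{theorem}\label{thm2}
Let $\omega_0$ be bounded, radial and compactly supported, and let $\bv_0=\nabla^\perp\mathcal N*\omega_0$. For any $\Omega\in\R$, $0<\alpha<1/3$ and $\epsilon>0$, there is a uniformly rotating weak solution $\bv$ with angular velocity $\Omega$ such that
\[
\bv=\bv_0\ \text{ for }|x|\ge\epsilon,\qquad \|\bv-\bv_0\|_{C^\alpha(\R^2)}<\epsilon .
\]
Its relative velocity is wild, and its vorticity is not radial about any point.
\end{theorem}

The proof of Theorem \ref{thm1} has three layers. First we design a stream function $m$ and a Bernoulli function that is locally a function of $m$ off a Cantor set $Z$, but changes along the streamlines that pass through $Z$. This is a relative of Whitney's counterexample to Sard's theorem \cite{Wh}; see also \cite{ABC}. It needs a set of dimension $1+3\alpha$, which fits in the plane when $\alpha<1/3$.

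Next we force the fluid to follow this design by placing chains of discs along the edges of an infinite triangulation. Neighbouring discs nearly touch, and the fast flow in each gap pulls them together; compare \cite{Ke}. Each chain therefore behaves like a cable under high tension. By Maxwell's correspondence between stresses and convex polyhedra \cite{Ma}, the cables form a web in equilibrium, and the web can carry all the loads that the fluid exerts. Balanced networks were used for a different elliptic problem in \cite{AMPW}.

Finally, each disc is realized as a strong shielded vortex, and so is a circular container to which the web is anchored. For this we combine partial balayage \cite{GS} with small vortex cores in the spirit of \cite{Tu}. One application of the Schauder--Tychonoff theorem then balances the forces on all scales at once.

Section \ref{s2} collects the tools. Section \ref{s3} builds the self-similar skeleton, and Section \ref{s4} studies the flow around its discs. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{s5} and \ref{s6}.

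\medskip
{\bf Notations:}
\begin{itemize}
\item $B_r(x)$ is the open disc of centre $x$ and radius $r$, and $B_r=B_r(0)$.
\item $\mathsf H$ and $\sgn$ are the Heaviside and sign graphs, with $\mathsf H(0)=[0,1]$ and $\sgn0=[-1,1]$.
\item Six parameters are fixed in this order: $M$ large, $n$ large, $\delta$ small, $\gamma$ small, $K$ large, $\eps$ small. A constant $C$ may depend on the parameters fixed before the one under discussion. A subscript names the last parameter on which it depends.
\end{itemize}

\section{Preliminaries}\label{s2}

\subsection{Moments of the stress}
Let $\psi$ be a $C^1$ function with locally bounded Laplacian, and let $E$ be locally Lipschitz. Put
\[
\St[\psi,E]=\nabla\psi\otimes\nabla\psi-\big(\tfrac12|\nabla\psi|^2+E\big)I .
\]
For $\bu=\nabla^\perp\psi$ and $p=E-\frac12|\bu|^2$ we have $\bu\otimes\bu+pI=-\St$, and $\Div\St=\Delta\psi\nabla\psi-\nabla E$. So both \eqref{euler} and \eqref{bern} hold wherever
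\begin{equation}\label{gradE}
\nabla E=\Delta\psi\,\nabla\psi\quad\text{a.e.}
\end{equation}
Let $\Gamma$ be an oriented curve, with unit normal $\nu$ pointing to its right. The \emph{moment} of a continuous symmetric matrix field $\St$ along $\Gamma$ is the affine function
\[
\M_\Gamma[\St](y)=\int_\Gamma (y-x)^\perp\cdot\St(x)\nu\,\d s(x).
\]
Its gradient is the force $\int_\Gamma\St\nu\,\d s$, turned by a right angle. Loops that are homologous in a region where $\Div\St=0$ have the same moment. For $\St=\cof\nabla^2\Pi$ the integrand is the differential of $\Pi+(y-x)\cdot\nabla\Pi$, so the moment vanishes on every loop.

\subsection{Two nearly touching discs}
Let $D$ be a closed disc of radius $r$. Let $D'$ be either a closed disc of radius $r'$ disjoint from $D$, or the complement of an open disc of radius $r'>r$ containing $D$. Put $1/r_*=1/r+1/r'$ in the first case and $1/r_*=1/r-1/r'$ in the second. Let $g=\dist(D,D')>0$, and let $x_*$ be the point of $D$ nearest to $D'$.

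\begin{lemma}\label{gap}
Fix $0<\rho<r/2$. Let $v$ be continuous and bounded in $B_\rho(x_*)$, harmonic outside $D\cup D'$, and equal on $D$ and $D'$ to constants that differ by $Q$. Let $\Gamma$ be the arc of $\{\dist(\cdot,D)=g/2\}$ in $B_{\rho/2}(x_*)$, with either orientation. Let $\mathsf d$ be the signed distance to the line of centres, positive at the end of $\Gamma$. Then
\[
g^{3/2}\,\M_\Gamma\big[\St[v,0]\big]-\pi Q^2(r_*/8)^{1/2}\,\mathsf d\longrightarrow0\qquad\text{as }g\to0,
\]
uniformly when $r,r',r_*$ stay in a compact subset of $(0,\infty)$ and $\sup|v|$ stays bounded.
\end{lemma}

\begin{proof}
Let $a\in D$ and $a'\in D'$ be the two points that are symmetric with respect to both circles. The bounded harmonic function outside $D\cup D'$ with the given constant boundary values is
\[
\Upsilon=k\ln\frac{|x-a|}{|x-a'|}+\text{const},\qquad |a-a'|\sim(8gr_*)^{1/2},\qquad k^2\sim\frac{Q^2r_*}{2g}.
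\]
The difference $v-\Upsilon$ is bounded and vanishes on both circles. Logarithmic barriers give $|v-\Upsilon|\le C\dist(\cdot,D\cup D')$ in $B_{3\rho/4}(x_*)$, and hence $|\nabla(v-\Upsilon)|\le C$ on $\Gamma$. On the whole circle containing $\Gamma$ we have $|\nabla\Upsilon|\le C/(g+|x-x_*|^2)$. Replacing $v$ by $\Upsilon$, and $\Gamma$ by that circle, therefore changes the moment by $O(g^{-1/2})$. The circle encloses $a$ but not $a'$. So for the positive orientation the moment is that of the force $2\pi k^2(a'-a)/|a'-a|^2$ applied at $a$, which gives the claim. Reversing the orientation changes the sign of both terms.
\end{proof}

\subsection{Vortex cores}
Fix a smooth, radially nonincreasing function $\varrho$, equal to $1$ in $B_1$ and to $0$ outside $B_{11/10}$. Put $\mathfrak m=\int\varrho$, $W_*=\mathcal N*\varrho$ and $\mathcal A=\overline{B_2}\setminus B_{1/2}$. If $W$ is radial on $\mathcal A$ and $\nabla W$ is close to $\nabla W_*$ in $C^2$, then $W$ is strictly decreasing. We define $F$ by $F(W)=\varrho$, and extend it by $1$ above and by $0$ below.

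\begin{lemma}\label{core}
There is $c>0$ with the following properties. Let $\|\nabla W-\nabla W_*\|_{C^2(\mathcal A)}\le c$, and let $\mathsf p\in C(\mathcal A)$ satisfy $\osc\mathsf p\le c$.
\begin{itemize}
\item[(a)] There are a continuous function $\zeta$, supported in the interior of $\mathcal A$, and an affine function $\ell$ such that $\Psi=W+\mathcal N*\zeta+\mathsf p$ satisfies
\[
\varrho+\zeta=F(\Psi+\ell)\ \text{ on }\mathcal A,\qquad \int\zeta\,\d y=0,\qquad\int y\,\zeta\,\d y=0 .
\]
The function $\zeta$ depends continuously on $\mathsf p$, and $\|\zeta\|_\infty+\|\mathcal N*\zeta\|_{L^\infty(\R^2)}\le C\osc\mathsf p$.
\item[(b)] Suppose also that $\Psi\in C^1(\mathcal A)$ and $-\Delta\Psi=F(\Psi+\ell)+c'$ for a constant $c'$. Near each boundary circle $\Delta\Psi$ is constant, and we take $E=\Psi\Delta\Psi$ there. Then the moments of $\St[\Psi,E]$ along the positively oriented circles satisfy
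\[
\M_{\p B_2}(y)-\M_{\p B_{1/2}}(y)=\mathfrak m\,y^\perp\cdot\nabla\ell .
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) Constants in $W$ and $\mathsf p$ are absorbed by $F$ and $\ell$. We apply the implicit function theorem to $(\zeta,\ell)\in C(\mathcal A)\times\R^3$. The linearization at $W=W_*$, $\mathsf p=0$ is Fredholm of index zero, so it suffices to show that it is injective. Let $V=\varrho'/W_*'\ge0$. An element of the kernel gives a solution $z=\mathcal N*\zeta+\ell$ of $-\Delta z=Vz=\zeta$ in $\R^2$. We expand $z$ in angular modes.

Since $\int Vr\,\d r\le2(11/10)^2<3$, the radial solution with $z(0)=1$ stays above $1-3\ln(11/10)>0$ on the support of $V$. It is therefore excluded by $\int\zeta=0$. The regular solutions of mode one are the derivatives of $W_*$. For them $\zeta$ is a derivative of $\varrho$, which is excluded by $\int y\zeta=0$. For a mode $k\ge2$, the quotient $\varphi=z_k/W_*'$ tends to zero at $0$ and at $\infty$, and it solves $(rW_*'^2\varphi')'=(k^2-1)r^{-1}W_*'^2\varphi$. Hence it vanishes.

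The support property holds because $F$ is constant near the boundary values of $W$. The potential $\mathcal N*\zeta$ is bounded because $\int\zeta=0$.

(b) Let $\mathcal F'=F$ and $\tilde E=-c'\Psi-\mathcal F(\Psi+\ell)$. Then $\Div\St[\Psi,\tilde E]=(\varrho+\zeta)\nabla\ell$. Up to constants, $\tilde E=E$ near $\p B_2$ and $\tilde E=E-\ell$ near $\p B_{1/2}$. So the difference of the moments is $\int_{\R^2}(\varrho+\zeta)(x)\,(y-x)^\perp\cdot\nabla\ell\,\d x$, and this equals $\mathfrak m\,y^\perp\cdot\nabla\ell$.
\end{proof}

\section{The self-similar skeleton}\label{s3}

\subsection{The Cantor set}
Fix $\alpha\in(0,1/3)$. For a large integer $M$ put
\[
\sigma=1/M,\qquad\lambda=\sigma^{1/(1+\alpha)},\qquad L=\lceil\lambda^{-2\alpha}\rceil,\qquad N=(2M+1)L .
\]
Then $L\sigma\le\frac12$ and $N\le5\lambda^{-1-3\alpha}$. Let $T$ be a closed equilateral triangle with centre $0$ and inradius $3$, and tile the plane by translates of $\pm\lambda T$. Since $1+3\alpha<2$, for large $M$ we can choose $N$ tiles $T_j=S_j(T)$, with $S_j(x)=z_j+\lambda x$, such that the discs $S_j(\overline{B_7})$ are disjoint and lie in $B_1$. This is where we use $\alpha<1/3$.

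For a word $w=j_1\dots j_l$ of length $|w|=l$, put $S_w=S_{j_1}\circ\dots\circ S_{j_l}$ and $z_w=S_w(0)$. The set
\[
Z=\bigcap_l\bigcup_{|w|=l}S_w(T)
\]
is totally disconnected and has measure zero. Its dimension is $\ln N/\ln(1/\lambda)$, which is less than $d$ for large $M$. The regions
\[
V_\varnothing=\overline{B_{30}}\setminus\bigcup_jS_j(B_5),\qquad V_w=S_w(\overline{B_6})\setminus\bigcup_jS_{wj}(B_5)\quad(w\ne\varnothing)
\]
cover $\overline{B_{30}}\setminus Z$.

On $V_w$ with $|w|=l$ we use \emph{local units}: $\lambda^l$ for lengths and $\sigma^l$ for stream functions. The resulting units are $\lambda^{\alpha l}$ for velocity, $\lambda^{(\alpha-1)l}$ for vorticity, $\lambda^{2\alpha l}$ for stress and $\sigma^{2l}$ for moments. The units of overlapping regions differ by fixed factors. Outside Section \ref{ss-model}, all estimates in $\overline{B_{30}}\setminus Z$ are in local units unless stated otherwise, and their constants do not depend on $w$.

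\subsection{A model for Bernoulli's function}\label{ss-model}

\begin{lemma}\label{model}
There are Lipschitz functions $m$ and $A$ on $\R^2$, smooth off $Z$, a function $\Pi\in C^\infty(\R^2\setminus Z)$, and a function $\B(x,t)$ that is continuous on the closure of
\[
\mathcal G=\{(x,t):x\notin Z,\ |t-m(x)|\le3A(x)\},
\]
with the following properties.
\begin{itemize}
\item[(a)] Outside $B_3$ we have $m=0$ and $A=A_0$, a positive constant. In local units, $|\nabla m|+|\nabla A|\le C_M$ and $C_M^{-1}\le A\le C_M$.
\item[(b)] Near each point of $\mathcal G$, $\B$ is a smooth function of $t$ alone. It vanishes for $|x|\ge2$. On $\mathcal G$, in local units,
\[
|\p_t\B|+|\B I-\cof\nabla^2\Pi|\le C_M .
\]
\item[(c)] Let $w\ne\varnothing$, let $\Gamma\subset S_w(B_6\setminus B_4)$ wind once around $z_w$, and let $\psi\in C^1$ satisfy $|\psi-m|\le3A$ on $\Gamma$. Then $\int_\Gamma\B(x,\psi)\,\d\psi$ equals a number $\mu_w$ that depends only on $w$. Moreover $\mu_w=\sum_j\mu_{wj}$, and these terms have one sign. Finally, $\mu_1=-\mu_2>0$ and $\mu_j=0$ for $j\ge3$.
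\end{itemize}
\end{lemma}

\begin{proof}
Let $k_1,\dots,k_N$ list each integer of $[-M,M]$ exactly $L$ times, with $k_1=k_2=0$. Choose disjoint intervals $\xi_j+\sigma'[-7,7]\subset(-\frac12,\frac12)$, with $\sigma'>0$ small, and put
\[
S_j'(\xi,t)=\big(\xi_j+\sigma'\xi,\ \sigma(k_j+t)\big),\qquad(\xi_w,t_w)=S'_w(0).
\]
The sets $S_j'(\overline{B_7})$ lie in $B_{3/2}$ and have disjoint horizontal projections. Any two orientation-preserving embeddings of finitely many disjoint closed discs into $B_2$ differ by a compactly supported diffeomorphism \cite[Chapter 8]{Hi}. So there is a diffeomorphism $\Theta$, compactly supported in $B_2$, with $\Theta\circ S_j=S_j'$ on $\overline{B_7}$.

Let $A_0=\sigma/10$. Let $A_*$ be smooth, with values in $[\sigma A_0,A_0]$, equal to $\sigma A_0$ on $B_1$ and to $A_0$ outside $B_2$. On $S_w(B_7)\setminus\bigcup_jS_{wj}(B_2)$, with $\R^2$ in place of $S_w(B_7)$ for the empty word, define
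\[
X=S'_w\circ\Theta\circ S_w^{-1},\qquad A=\sigma^{|w|}A_*\circ S_w^{-1}.
\]
These formulas agree on overlaps and extend continuously to $Z$. Put $m=\chi X_2$, where $\chi\in C_c^\infty(B_3)$ equals $1$ on $B_{5/2}$. Then (a) holds.

Take $0\le\vartheta\in C_c^\infty(-1,1)$ with $\sum_{k\in\mathbb Z}\vartheta(t-k)=1$. Define
\[
\beta_1(t)=-\beta_2(t)=\vartheta(t/\sigma),\qquad\beta_j=0\ \ (j\ge3),\qquad
\beta_{wj}(t)=\frac{\beta_w(t)}{L}\,\vartheta\Big(\frac{t-t_{wj}}{\sigma^{|w|+1}}\Big)\ \ (w\neq\varnothing).
\]
Then $\beta_w$ is supported in $|t-t_w|<\sigma^{|w|}$, and $\sum_j\beta_{wj}=\beta_w$. This also holds for the empty word if we set $\beta_\varnothing=0$. Let
\[
b_l(\xi,t)=\sum_{|w|=l}\beta_w(t)1_{\{\xi>\xi_w\}} .
\]
The difference $b_{l+1}-b_l$ is a sum of one term for each word $w$ of length $l$. That term is supported in $S_w'([-1,1]^2)\subset S'_w(B_{3/2})$, it is $O(L^{-l})$, and its $t$-derivative is $O((L\sigma)^{-l})$. Hence $b_l$ converges uniformly to a function $b$, and $|\p_tb_l|\le C(L\sigma)^{-l}$ because $L\sigma\le\frac12$. On $S_w'(B_7)$, with $|w|=l$, we have
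\begin{equation}\label{bl}
b_l=g_w(t)+\beta_w(t)1_{\{\xi>\xi_w\}}
\end{equation}
for a smooth function $g_w$. It follows that $\osc b\le CL^{-l}\le C\lambda^{2\alpha l}$ on that set. On $S'_w(B_7)\setminus\bigcup_jS'_{wj}(B_2)$ we have $b=b_{l+1}$, which is locally a smooth function of $t$ alone.

Put $\B(x,t)=b(X_1(x),t)$ for $|x|<2$, and $\B=0$ otherwise. If $x\in V_w\cap B_2$ and $(x,t)\in\mathcal G$, then $(X_1(x),t)$ differs from $X(x)$ by a vertical shift of at most $\frac3{10}\sigma^{l+1}$. So it lies in $S'_w(B_7)\setminus\bigcup_jS'_{wj}(B_4)$. Also $\B=0$ near the points of $\mathcal G$ with $|x|=2$. This gives the continuity of $\B$ and all of (b) except the bound involving $\Pi$, since $(L\sigma)^{-l}\le\lambda^{(\alpha-1)l}$.

For that bound, let $\chi_w=\chi'\circ S_w^{-1}$, where $\chi'\in C_c^\infty(B_7)$ equals $1$ on $B_6$. Let $b^w=b(\xi_w,t_w)$ for $w\ne\varnothing$ and $b^\varnothing=0$, and set
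\[
\Pi=\sum_{w,j}\tfrac12\,(b^{wj}-b^w)\,\chi_{wj}\,|x-z_{wj}|^2 .
\]
On $V_w$ both $\nabla^2\Pi$ and $\B I$ equal $b^wI+O(L^{-l})$.

In (c), the point $(X_1,\psi)$ stays outside $S'_w(B_2)$, so $\B$ is given by \eqref{bl}. The term $g_w(\psi)\,\d\psi$ is exact. On the vertical line through $z_w$, the value of $\psi$ lies above the support of $\beta_w$ in the upper part of the annulus and below it in the lower part. Hence the integral equals $\mu_w=\int_\R\beta_w\,\d t$.
\end{proof}

\subsection{A web in equilibrium}
Consider the three corners of $T$ and the vertices of the tiling that lie in $B_2$. Lift these points to the paraboloid $|x|^2-36$, and take the lower convex envelope. Perturb the heights of the interior points slightly, so that all faces become triangles. We obtain a triangulation of $T$ and a convex piecewise affine function $\Phi_*$, which vanishes on $\p T$ and has a strictly positive jump of normal derivative across each interior edge.

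The tiles in $B_{3/2}$ are faces, because their circumscribed discs contain no other vertex. The jump across the sides of each $T_j$ is $12\lambda$ before the perturbation, so it is at least $\lambda$ afterwards. On the three faces adjacent to the sides of $T$ we have $|\nabla\Phi_*|\le37$, since the opposite vertex is at distance at least $1$ from the side.

The images under all the maps $S_w$ of the faces other than $T_1,\dots,T_N$ form the \emph{coarse triangulation} of $T\setminus Z$. Extend $\Phi_*$ by zero and put
\[
\Phi^c=\sum_w\sigma^{2|w|}\,\Phi_*\circ S_w^{-1}.
\]
For large $M$ we have $37\sigma^2/\lambda<\lambda$. So $\Phi^c$ has a positive jump across each interior coarse edge. We now fix $M$.

Cut every coarse triangle into $n^2$ similar triangles, and call the vertices of this fine triangulation \emph{nodes}. Join each node on $\p T$ to the circle $\p B_{10}$ by a radial segment. We regard the \emph{container} $D_0=\R^2\setminus B_{10}$ as one more node, with \emph{position} $x_0=0$, at which all the radial edges end. This gives a planar graph. Its faces are the fine triangles and $3n$ \emph{outer faces}. Every face has exactly three nodes, whose positions are affinely independent. The line containing an edge passes through the positions of its two nodes.

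\begin{lemma}\label{web}
There are affine functions $\Phi_P$, one for each face $P$, with the following property. If an edge $e$ separates $P$ from $P'$, and $\mathsf d_e$ is the signed distance to its line, positive on the side of $P$, then
\[
\Phi_P-\Phi_{P'}=\tau_e\,\mathsf d_e,\qquad\tau_e>0 .
\]
In local units the tensions $\tau_e$ take only finitely many values.
\end{lemma}

\begin{proof}
For a coarse vertex $a$, let $\mathsf b_a$ be its hat function, and let $l(a)$ be the first generation in which $a$ appears. Let $\iota$ be the piecewise linear interpolant of $s^2$ at the multiples of $1/n$. Put
\[
\Phi=\Phi^c+c\sum_a\sigma^{2l(a)}\iota(\mathsf b_a),\qquad c>0 .
\]
A fine edge inside a coarse triangle lies on a line $\mathsf b_a=k/n$ with $0<k<n$, so $\Phi$ has a positive jump across it. For small $c$, the jumps across the interior coarse edges stay positive. For a fine triangle $P$, let $\Phi_P=\Phi|_P$.

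For an outer face, let $\Phi_P$ agree with $\Phi$ at the two nodes on $\p T$ and equal $-C_0$ at the origin. The jump across a radial edge that starts inside a side of $T$ is positive, because $\Phi$ has a convex corner along that side at each node. The jumps across $\p T$ and across the three remaining radial edges are positive for large $C_0$. The last assertion follows from self-similarity.
\end{proof}

\subsection{Chains of discs}\label{ss-discs}
In local units the fine triangles have size comparable to $1/n$ and angles bounded below, with constants independent of $n$. The radial edges meet $\p T$ at angles of at least $\pi/6$. Place a closed disc at each node other than $0$. Fill the rest of each edge with an odd number of equal closed discs, centred on the edge and tangent in succession. Consecutive discs along an edge, including those of its end nodes, are called \emph{neighbours}. We take the radii comparable to $1/n$, and so small that discs which are not neighbours are at distance at least $1/(C_Mn)$. This is the \emph{reference position}.

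Denote the discs by $D_i$, with centres $x_i$ and radii $r_i$, and include $D_0$ among them. Give the nodes the sign $s_i=1$, and let the signs alternate along each edge. Evaluating at the reference centres, put
\[
A_i=A(x_i),\qquad c_i=m(x_i)+s_iA_i\quad(i\ne0),\qquad c_0=A_0 .
\]
By Lemma \ref{model}(a), on any face whose boundary carries $D_i$,
\begin{equation}\label{slow}
|c_i-m-s_iA|\le C_M/n,\quad\text{and the left side vanishes on outer faces.}
\end{equation}

Choose $\rho_i$ comparable to $1/n$, and let $N_i$ be the $3\rho_i$-neighbourhood of $D_i$. We take $\rho_i$ so small that the following hold with room to spare:
\begin{itemize}
\item $N_i$ and $N_j$ are disjoint unless $D_i$ and $D_j$ are equal or neighbours;
\item $N_i$ meets only faces whose boundary carries $D_i$;
\item $N_i$ does not meet $B_{r_j/2}(x_j)$ for $j\ne i,0$.
\end{itemize}
All these choices are made self-similarly. Thus, up to local units and additive constants in the $c_i$, only finitely many local configurations occur.

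We now open the gaps. Let $e$ be an edge from a node $i\ne0$ to a node $j$. Let $\mathbf t$ be its unit tangent, and $\mathbf n$ its unit normal pointing from the face $P'$ into the face $P$. List its discs as $D^0=D_i,D^1,\dots,D^k,D^{k+1}=D_j$. For the pair $D^l,D^{l+1}$ in reference position, let $Q_l$ be the difference of their values $c$, let $r_{*,l}$ be as in Lemma \ref{gap}, and let $\varsigma_l$ be the $\mathbf t$-component of the vector from the first centre to the second. The last $\varsigma_l$ is negative if $j=0$, but in every case
\begin{equation}\label{sumne}
\textstyle\sum_l\varsigma_l=(x_j-x_i)\cdot\mathbf t\ne0 .
\end{equation}

Let $\pi_e=(\theta_0,\dots,\theta_k,h_1,\dots,h_k)$ satisfy $|\pi_e|\le\delta$, and put $h_0=h_{k+1}=0$. Keeping the two nodes fixed, we move $D^1,\dots,D^k$ and change their common radius so that the centre of $D^l$ has $\mathbf n$-coordinate $h_l$ and
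\begin{equation}\label{gaps}
\dist(D^l,D^{l+1})=\gamma\bigg(\frac{\pi Q_l^2(r_{*,l}/8)^{1/2}}{\tau_e+\theta_l}\bigg)^{2/3},\qquad0\le l\le k .
\end{equation}
For a given radius, these conditions determine the $\mathbf t$-spacings of the centres. The sum of the spacings has derivative $2k$ with respect to the radius at the reference position. So, by the implicit function theorem, exactly one nearby radius closes the chain, and it depends continuously on $\pi_e$. The centres move by $O(\delta+\gamma)$ and the radius changes by $O(\delta^2+\gamma)$. From now on $D_i$, $x_i$, $r_i$ and $N_i$ refer to this displaced position. The numbers $c_i$, $A_i$ and $\rho_i$ are unchanged.

\section{The flow around the discs}\label{s4}

\subsection{Discs as shielded vortices}
For $i\ne0$ put $y=(x-x_i)/(\eps r_i)$. Let $G_i$ be the $C^1$ function, radial about $x_i$ and zero outside $D_i$, with
\[
\Delta G_i=1_{D_i}-\frac{\pi}{\mathfrak m\eps^2}\,\varrho(y).
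\]
For the container put $y=\eps x$ and $R=\eps^{-2}$. Let $G_0$ be the radial $C^1$ function, zero in $B_{10}$, with
\[
\Delta G_0=\big((1+\eps')\varrho(y)-\eps'\big)1_{B_R\setminus B_{10}} .
\]
Here $\eps'\sim\mathfrak m\eps^2/\pi$ is chosen so that the right side has integral zero, which makes $G_0$ constant outside $B_R$. Each $G_i$ is nondecreasing with the depth in $D_i$. Near $\p D_i$ it is independent of $\eps$, and at depth $t$ it equals $t^2/2+O(t^3)$.

Let $K_i=K$ in the local units of $D_i$, with $K_0=K$. Put $K_\infty=\eps'K$ and $G_\infty=(G_0(R)-G_0)/\eps'$. The \emph{ring} of $D_i$ is the set $\{y\in\mathcal A\}$. On it,
\begin{equation}\label{ring}
s_iK_iG_i=\Lambda_iW_i(y),
\end{equation}
where $\Lambda_i$ is a number with $|\Lambda_i|\ge1$, the profile $W_i$ depends only on $\eps$ and on whether $i=0$, and $\nabla W_i\to\nabla W_*$ in $C^2(\mathcal A)$ as $\eps\to0$.

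The stream function will be $v+\sum s_iK_iG_i$, up to small corrections. To find $v$, let $U_i$ be the $\rho_i$-neighbourhood of $D_i$, intersected with $B_{20}$ when $i=0$. Define the monotone graphs
\begin{align*}
\PP_i(x,v)&=s_iK_i1_{U_i}\big[\mathsf H\big(s_i(v-c_i)+K_iG_i\big)-1_{D_i}\big],\\
\PP_\infty(x,v)&=K_\infty1_{\{|x|>R/2\}}\big[\sgn(v-c_0-K_\infty G_\infty)+1_{B_R}\big],
\end{align*}
and let $\PP$ be their sum. We shall use two facts repeatedly:
\begin{equation}\label{signs}
(v-c_i)\PP_i\ge0\ \text{ everywhere},\qquad s_i\PP_i\ge0\ \text{ outside }D_i .
\end{equation}
Likewise $(v-c_0)\PP_\infty\ge0$.

Let $\mathsf w$ equal $\min\{1,\dist(x,Z)\}^{\alpha-1}$ in $B_{30}$, which is comparable to the local unit of vorticity. Let $\mathsf w=R^{-2}$ in $B_{R/3}\setminus B_{R/4}$, and $\mathsf w=0$ elsewhere. Set
\[
\mathcal X=\big\{(\pi,f):\ |\pi_e|\le\delta\text{ for every edge }e,\ |f|\le\mathsf w/K\big\}.
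\]
With the product topology for $\pi=(\pi_e)$ and the weak-$*$ topology for $f/\mathsf w$, this set is convex, compact and metrizable.

Given $(\pi,f)\in\mathcal X$, let $J(x,v)\ge0$ be the sum of the primitives of the $\PP_i$ that vanish at $c_i$ and of the primitive of $\PP_\infty$ that vanishes at $c_0$. Let $v$ minimize
\[
\int_{B_{3R}}\Big(\tfrac12|\nabla v|^2+J(x,v)+f\,(v-m)\Big)\d x
\]
among the $H^1$ functions with $v=c_0$ on $\p B_{3R}$ and $|v-m|\le3A$. The function $m+A$ is admissible. On admissible functions, the last two terms of the integrand are bounded uniformly on $\mathcal X$. The functional is strictly convex, so $v$ exists and is unique. By dominated convergence and uniqueness, $v$ depends continuously on $(\pi,f)$ in $L^2$.

By the regularity theory for obstacle problems \cite{KS}, $v$ has locally bounded Laplacian off $Z$. It is a subsolution of
\begin{equation}\label{veq}
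\Delta v\in\PP(x,v)+f
\end{equation}
where $v>m-3A$, and a supersolution where $v<m+3A$. Put $q_i=s_i(v-c_i)$.

\begin{proposition}\label{pin}
If the parameters are chosen in the stated order, the following hold for all $(\pi,f)\in\mathcal X$.
\begin{itemize}
\item[(a)] $|v-m|\le2A$, so \eqref{veq} holds off $Z$. Moreover $v=c_0$ for $|x|\ge2R$.
\item[(b)] $|q_i|\le C_\gamma\big(K^{-1/3}+\dist(x,D_i)\big)$ in $N_i$.
\item[(c)] $q_i<0$ where $\rho_i/2\le\dist(x,D_i)\le2\rho_i$, and $q_i\le0$ where $K^{-1/3}\le\dist(x,D_i)\le2\rho_i$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix $i$ and write $q=q_i$. Let $t$ be the signed distance to $\p D_i$, positive outside $D_i$. The constraint gives $|q|\le C_M$ in $N_i$. In $N_i\cap B_{20}$, only $\PP_i$ and the terms $\PP_j$ of the neighbours occur. Neighbours have $s_j=-s_i$ and $s_i(c_i-c_j)=2A_i+O(1/n)$. So \eqref{signs} gives, in that set,
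\begin{align}
\Delta q&\ge K1_{\{0<t<\rho_i\}}-C/K&&\text{on }\{q>0\},\label{sub}\\
\Delta q&\le-K1_{\{t<0,\ q<-KG_i\}}+C/K&&\text{on }\{q<0\},\text{ outside the neighbouring discs.}\label{sup}
\end{align}

\emph{Step 1: near the circles.} Choose $C_1\geq1$ and $g_*>0$, depending on $\gamma$, such that $g_*$ is less than $\rho_i$ and than all the adjacent gaps, and
\[
C_1g_*\le\tfrac1{10},\qquad|\Delta t|\le C_1,\qquad G_i\le t^2\qquad\text{for }|t|\le g_* .
\]
Let $\kappa=K^{-2/3}$. Put $|s|_\kappa=|s|$ for $|s|\ge\kappa$ and $|s|_\kappa=(s^2+\kappa^2)/(2\kappa)$ otherwise, and define
\[
\Xi(s)=C_2\big(|s|_\kappa-2C_1s^2\big),\qquad C_2=4C_M/g_* .
\]
For $|t|\le g_*$, the functions $\Xi(t\mp\kappa)$ are positive, and they exceed $|q|$ on $|t|=g_*$. Their Laplacian is at most $-2C_1C_2$ where $|t\mp\kappa|>\kappa$, and at most $C_2/\kappa\ll K$ everywhere.

The layer $0<t<2\kappa$ lies where the term $K$ acts in \eqref{sub}. The maximum principle therefore gives $q\le\Xi(t-\kappa)$. In the layer $-2\kappa<t<0$ we have $KG_i\le4K\kappa^2$. So \eqref{sup} gives $-q\le\Xi(t+\kappa)+4K\kappa^2$. Hence $|q|\le C_\gamma(K^{-1/3}+|t|)$ for $|t|\le g_*$.

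The same argument applies at the circle $\p B_R$, with $q=c_0-v$, the disc $B_R$, the profile $G_\infty$ and the unit of length $R$. The stiffness is then $K_\infty R^2\ge K$. Thus $|v-c_0|\le CK^{-1/3}$ on $\p B_R$.

\emph{Step 2: inside the discs.} For $i\ne0$, \eqref{sub}, \eqref{sup} and the maximum principle give $|q|\le C_\gamma K^{-1/3}$ in $D_i$. For $i=0$ we argue in the same way in $B_R\setminus B_{10}$ and in $B_{3R}\setminus B_R$. The Green potential of $\mathsf w$ in the first annulus is bounded independently of $\eps$, because $\mathsf w$ is supported within bounded ratios of its two boundary circles. This proves (b). By \eqref{sub} and a radial barrier we also obtain
\begin{equation}\label{collar}
q\le C_\gamma K^{-1/3}+C_nt\qquad\text{for }0\le t\le3\rho_i ,
\end{equation}
with a slope that does not depend on $\gamma$.

\emph{Step 3: in the faces.} Let $P$ be a face. Let $c_P^+$ and $c_P^-$ be the largest and smallest of the values $c_i$ on its boundary. Each point of $\p P$ either lies in a disc or is within $C_n(\delta+\gamma)$ of two discs of opposite signs. By Step 2 and \eqref{collar},
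\begin{equation}\label{face}
c_P^--\mathsf e\le v\le c_P^++\mathsf e,\qquad\mathsf e=C_n(\delta+\gamma)+C_\gamma K^{-1/3},
\end{equation}
on $\p P$. By \eqref{signs}, $\Delta v\ge-C/K$ in $P\cap\{v>c_P^+\}$ and $\Delta v\le C/K$ in $P\cap\{v<c_P^-\}$. So \eqref{face} holds in all of $P$, with a larger $C_\gamma$. Together with \eqref{slow} and Step 2, this gives $|v-m|\le2A$.

\emph{Step 4: in the collars.} By \eqref{slow} and \eqref{face}, $q\le\mathsf e_i$ in the shell $\{0<t<3\rho_i\}$. Here $\mathsf e_i=\mathsf e+C_M/n$ for $i\ne0$, and $\mathsf e_0=\mathsf e$. Where $q>-A_i$ we have $s_i(v-c_j)>0$ for every neighbour, so $\Delta q\ge-C/K$ in the shell by \eqref{signs}. Hence $Y=\min\{-q,A_i\}+\mathsf e_i$ is nonnegative in the shell and satisfies $\Delta Y\le C/K$.

By (b), $Y\ge A_i$ on the part of a neighbouring disc that lies in the shell, and this part contains a ball of radius comparable to $\rho_i$. The weak Harnack inequality gives
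\[
Y\ge c_*A_i-C/K\qquad\text{for }\rho_i/2\le t\le2\rho_i .
\]
For $i\ne0$ the constant $c_*>0$ is independent of $n$, by scale invariance. For $i=0$ it may depend on $n$, but $\mathsf e_0$ has no term $C_M/n$. Choosing first $n$, then $\delta,\gamma$, and then $K$, we obtain $q<0$ in this range.

Finally, suppose that $q\le C$ in $B_r(x)$, that $\Delta q\ge K/2$ on $\{q>0\}$, and that $Kr^2\ge8C$. Comparison with $\frac K8|\cdot-x|^2$ gives $q(x)\le0$. With $r=K^{-1/3}$ and \eqref{sub}, this completes (c). Applied to $\pm(v-c_0)$ with stiffness $K_\infty$ and $r=R/2$, it gives $v=c_0$ on $\p B_{2R}$. The maximum principle then completes (a).
\end{proof}

Since $\Delta v$ is locally bounded off $Z$, uniformly on $\mathcal X$, the map $(\pi,f)\mapsto v$ is continuous with values in $C^1_{\rm loc}(B_{3R}\setminus Z)$. We extend $v$ by $c_0$ to the plane. By (c), and because $\Delta v=0$ a.e.\ on level sets of $v$,
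\begin{equation}\label{almost}
|\Delta v|\le C/K\quad\text{at distance more than $K^{-1/3}$ from all the discs.}
\end{equation}

\subsection{The forces in the gaps}
Choose a base point $x_P$ in each face, away from the discs. In the notation of Section \ref{ss-discs}, let $\Gamma_{e,l}$ be a path from $x_{P'}$ to $x_P$, inside $P\cup P'$, that crosses the chain only between $D^l$ and $D^{l+1}$. There it follows the arc of Lemma \ref{gap}, with $D=D^l$. We require it to have bounded length, to stay at distance at least $\gamma/C_n$ from all discs, and, outside that arc, to stay at distance at least $1/C_n$ from all points of near contact. We choose it self-similarly and continuously in $\pi_e$. Put
\begin{equation}\label{Mel}
\M_{e,l}=\gamma^{3/2}\,\M_{\Gamma_{e,l}}\big[\St[v,\eps\B(x,v)]+\eps\cof\nabla^2\Pi\big].
\end{equation}
Let $\mathsf d_{e,l}$ be the signed distance to the line through the centres of $D^l$ and $D^{l+1}$, positive on the side of $P$. Below, $o(1)$ denotes a quantity that is as small as we wish, uniformly on $\mathcal X$ and over all edges, once $\gamma$ is small, then $K$ is large, and then $\eps$ is small.

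\begin{lemma}\label{force}
We have $\M_{e,l}=(\tau_e+\theta_l)\,\mathsf d_{e,l}+O(\delta^2)+o(1)$.
\end{lemma}

\begin{proof}
By Lemma \ref{model}(b), the terms containing $\eps$ contribute $O(\eps)$. Fix $\gamma$, and take any sequence of edges, points of $\mathcal X$ and parameters with $K\to\infty$ and $\eps\to0$. Along a subsequence the local configuration is fixed and the nearby discs converge. By Proposition \ref{pin}(b) and \eqref{almost}, after subtracting constants, $v$ converges to a continuous function that is constant on each disc and harmonic outside them. The convergence is in $C^1$ near the path.

The limit is bounded independently of $\gamma$, and so is its gradient away from the points of near contact. Hence only the arc through the gap contributes more than $O(1)$ to the moment. Lemma \ref{gap} and \eqref{gaps} give the claim. The error $O(\delta^2)$ comes from the change of the radii.
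\end{proof}

\section{Wild stationary solutions}\label{s5}

\subsection{The fixed point}
We define a map $(\pi,f)\mapsto(\tilde\pi,\tilde f)$ on $\mathcal X$.

\emph{The new source.} For $i\ne0$ we have $\Delta v=f$ in $B_{r_i/2}(x_i)$, so the oscillation of $v$ on the ring of $D_i$ is $O(\eps)$. The function $v$ is bounded and harmonic in $B_{R/4}\setminus\overline{B_{30}}$. By Liouville's theorem in the punctured plane, its oscillation on the ring of $D_0$ also tends to zero with $\eps$.

Apply Lemma \ref{core}(a) with $W=W_i$ and $\mathsf p=v/\Lambda_i$, in the variable $y$. We obtain $\zeta_i$ and $\ell_i$. The functions $\phi_i=\Lambda_i(\mathcal N*\zeta_i)(y)$ are harmonic off the rings and tend to zero uniformly as $\eps\to0$.

For $i\ne0$, let $\chi_i$ be a fixed cutoff rescaled to $D_i$, equal to $1$ in $B_{r_i/4}(x_i)$ and supported in $B_{r_i/2}(x_i)$. Let $\chi_0$ equal $1$ for $30\le|x|\le R/4$, be supported in $20<|x|<R/3$, and satisfy $|\nabla^k\chi_0|\le C|x|^{-k}$ for $k=1,2$. Define
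\begin{equation}\label{psi}
\psi=v+\sum_i\big(s_iK_iG_i+\chi_i\phi_i\big).
\end{equation}

The \emph{island} of $D_i$ is $I_i=\{x\in U_i:q_i+K_iG_i>0\}$, with $\{|x|\ge20\}$ added when $i=0$. It contains the support of $\chi_i$. By Proposition \ref{pin}(c), it lies within $K^{-1/3}$ of $D_i$. So the islands are disjoint, they avoid the paths $\Gamma_{e,l}$, and $\psi=c_i$ on $\p I_i$. Let $\hat\psi=c_i$ on $I_i$ and $\hat\psi=\psi$ elsewhere. This function is continuous, and $|\hat\psi-m|\le3A$. Put
\[
\tilde f=\eps\,\p_t\B(x,\hat\psi)-\sum_i\big(2\nabla\chi_i\cdot\nabla\phi_i+\phi_i\Delta\chi_i\big).
\]
By Lemma \ref{model}(b), $|\tilde f|\le\mathsf w/K$ for small $\eps$.

\emph{The new chains.} Let $P_1,\dots,P_r$ be the faces around a node $i$, in cyclic order, and put $P_{r+1}=P_1$. Let $\M^i_s$ be the moment \eqref{Mel} along the path from $x_{P_s}$ to $x_{P_{s+1}}$ through the gap adjacent to $D_i$. Prescribe
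\begin{equation}\label{Sigma}
\Sigma_{P_1}(x_i)=0,\qquad\Sigma_{P_{s+1}}(x_i)=\Sigma_{P_s}(x_i)+\M^i_s(x_i)\qquad(1\le s<r).
\end{equation}
Each face $P$ receives three values at affinely independent points, and these define an affine function $\Sigma_P$. The line of centres of a gap adjacent to $D_i$ passes through $x_i$. So Lemma \ref{force} gives $\Sigma_P=O(\delta^2)+o(1)$.

For an edge $e$, let $\mathcal E_e\in\R^{2k+1}$ consist of
\begin{equation}\label{Ee}
\nabla(\M_{e,l}-\M_{e,l-1})\quad(1\le l\le k),\qquad
\mathbf n\cdot\nabla\big[\M_{e,0}-(\Phi_P+\Sigma_P)+(\Phi_{P'}+\Sigma_{P'})\big].
\end{equation}
With $\eta_l=(h_{l+1}-h_l)/\varsigma_l$ we have $\nabla\mathsf d_{e,l}=\mathbf n-\eta_l\mathbf t+O(\delta^2)+o(1)$. By Lemmas \ref{web} and \ref{force},
\[
\mathcal E_e=\mathcal L_e\pi_e+O(\delta^2)+o(1),
\]
where the linear map $\mathcal L_e$ has the components
\[
(\theta_l-\theta_{l-1})\mathbf n-\tau_e(\eta_l-\eta_{l-1})\mathbf t\quad(1\le l\le k),\qquad\theta_0 .
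\]
If these vanish, then every $\theta_l$ is zero and all the $\eta_l$ are equal. Since $\sum\varsigma_l\eta_l=0$, \eqref{sumne} then gives $\eta_l=0$, and so $h_l=0$. Thus $\mathcal L_e$ is invertible. Only finitely many such maps occur in local units. Therefore
\[
\tilde\pi_e=\pi_e-\mathcal L_e^{-1}\mathcal E_e
\]
satisfies $|\tilde\pi_e|\le\delta$, if we first take $\delta$ small and then choose $\gamma$, $K$ and $\eps$.

Each $\tilde\pi_e$, and the restriction of $\tilde f$ to any compact set disjoint from $Z$, depends continuously on finitely many $\pi_{e'}$ and on $v\in C^1_{\rm loc}$. So our map is continuous from $\mathcal X$ to itself. By the Schauder--Tychonoff theorem it has a fixed point, which we now consider. There $\tilde f=f$ and every $\mathcal E_e$ vanishes.

\subsection{The Euler equation off the Cantor set}
Let
\[
O=B_{1/(2\eps)}\setminus\Big(Z\cup\bigcup_{i\ne0}B_{2\eps r_i}(x_i)\Big).
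\]
By \eqref{veq}, \eqref{psi} and $\tilde f=f$,
\[
\Delta\psi=\eps\,\p_t\B(x,\hat\psi)+\sum_is_iK_i1_{I_i}\qquad\text{a.e.\ in }O\cap\{\nabla\psi\ne0\}.
\]
Here we used that $\psi=c_i$ wherever the graph $\mathsf H$ in $\PP_i$ is multivalued. By Lemma \ref{model}(b), $\B(x,c_i)$ and $\p_t\B(x,c_i)$ are constant on $I_i$. Hence \eqref{gradE} holds in $O$ with
\begin{equation}\label{E}
E=\eps\,\B(x,\hat\psi)+\sum_i1_{I_i}\big(s_iK_i+\eps\,\p_t\B(x,c_i)\big)(\psi-c_i).
\end{equation}

Beyond the ring of the container we have $\Delta\psi\in K_\infty\sgn(\psi-\psi_\infty)$, where $\psi_\infty=c_0+KG_0(R)$. So \eqref{gradE} holds there with $E=K_\infty|\psi-\psi_\infty|$. Since $\psi=\psi_\infty$ for $|x|\ge2R$, the moment along the outer circle of that ring is zero. For $i\ne0$, $\Delta\psi$ is constant in the disc enclosed by the ring of $D_i$, so the moment along its inner circle is zero.

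On each ring, \eqref{ring} shows that $\Psi=\psi/\Lambda_i$ satisfies the hypothesis of Lemma \ref{core}(b). Consequently, let $\Gamma$ be a loop that surrounds $D_i$ and no other disc, and no point of $Z$; for $i=0$, let it be homologous to $\p B_{15}$ in $O$. Then
\begin{equation}\label{torque}
\M_\Gamma\big[\St[\psi,E]\big](y)=a_i\,(y-x_i)^\perp\cdot\nabla\ell_i
\end{equation}
for some number $a_i\ne0$.

On the paths $\Gamma_{e,l}$ we have $\psi=\hat\psi=v$, and $\cof\nabla^2\Pi$ has zero moment along loops. So along loops made of these paths, \eqref{Mel} gives $\gamma^{3/2}$ times the moment of $\St[\psi,E]$.

The loop $\Gamma_{e,l}-\Gamma_{e,l-1}$ surrounds only $D^l$, and by \eqref{Ee} its moment has zero gradient. By \eqref{torque} that moment is zero. Hence all the $\M_{e,l}$ equal a single affine function $\M_e$.

For a node $i$, \eqref{torque} gives $\sum_{s=1}^r\M_s^i(x_i)=0$. So the recursion \eqref{Sigma} also holds for $s=r$. The affine function
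\[
\M_e-(\Phi_P+\Sigma_P)+(\Phi_{P'}+\Sigma_{P'})
\]
therefore vanishes at the positions of both nodes of $e$. By \eqref{Ee} its normal derivative vanishes too, so it is zero. The moments thus telescope, and we conclude:
\begin{equation}\label{loops}
\text{$\St[\psi,E]$ has zero moment along every loop made of the paths $\Gamma_{e,l}$.}
\end{equation}

By \eqref{torque} and \eqref{loops}, $\nabla\ell_i=0$ for every $i$. So $\Delta\psi$ is a function of $\psi$ on each ring. After adjusting an additive constant outside the ring of the container, $E$ extends across all the rings, and \eqref{gradE} holds in $\R^2\setminus Z$. Thus
\[
\bu=\nabla^\perp\psi,\qquad p=E-\tfrac12|\bu|^2
\]
satisfy \eqref{euler} and \eqref{bern} off $Z$. Outside $B_{2R}$, $\bu$ vanishes and $p$ is constant.

\subsection{Proof of Theorem \ref{thm1}}
All parameters are now fixed. In local units, $\psi-m$, $\nabla m$ and $\Delta\psi$ are bounded. Interior estimates therefore give, in the original units,
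\[
|\nabla\psi(x)|\le C\dist(x,Z)^\alpha,\qquad[\nabla\psi]_{C^\alpha(B_{\dist(x,Z)/2}(x))}\le C .
\]
Hence $\bu$, extended by zero on $Z$, belongs to $C^\alpha(\R^2)$. We have $v\in H^1_{\rm loc}$, and the sum in \eqref{psi} converges in $W^{1,\infty}$. So $\bu$ is the distributional skew gradient of $\psi$ in the whole plane, and $\Div\bu=0$. The island terms in $E$ are bounded in local units, so they tend to zero at $Z$. By Lemma \ref{model}, $E$ therefore extends continuously to $Z$. This proves (i).

It remains to pass across $Z$. Let $\mathbf F$ be a continuous field that is divergence free off $Z$, and let $\mathbf F_w$ be its outward flux through $\p S_w(B_5)$. For a test function $\varphi$ put
\[
\varphi_l=\varphi+\sum_{|w|=l}\chi_w\,\big(\varphi(z_w)-\varphi\big),
\]
with $\chi_w$ as in the proof of Lemma \ref{model}. Then $\varphi_l$ is constant on each $S_w(B_6)$ with $|w|=l$. Also $|\nabla\varphi_l|\le C$, and $\varphi_l=\varphi$ outside a set of area $O(N^l\lambda^{2l})$, which tends to zero. Therefore
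\begin{equation}\label{across}
-\int\mathbf F\cdot\nabla\varphi\,\d x=-\lim_{l\to\infty}\int\mathbf F\cdot\nabla\varphi_l\,\d x=\lim_{l\to\infty}\sum_{|w|=l}\varphi(z_w)\,\mathbf F_w .
\end{equation}

First let $\mathbf F$ be a row of $\St[\psi,E]$. The faces that touch the triangle $S_w(T)$ from outside carry a loop of paths $\Gamma_{e,l}$, and this loop is homologous to $\p S_w(B_5)$ in $\R^2\setminus Z$. By \eqref{loops}, $\mathbf F_w=0$. So \eqref{euler} holds in all of $\R^2$.

Next let $\mathbf F=E\bu$. The islands lie in small disjoint discs, so we may compute $\mathbf F_w$ along a loop $\Gamma\subset S_w(B_6\setminus B_4)$ that avoids them. By \eqref{E} and Lemma \ref{model}(c),
\[
\mathbf F_w=\int_\Gamma E\,\d\psi=\eps\int_\Gamma\B(x,\psi)\,\d\psi=\eps\mu_w .
\]
Since $\sum_{|w|=l}|\mu_w|=2\mu_1$, \eqref{across} shows that $\mu=\Div(E\bu)$ is a finite measure supported in $Z$. It is nonnegative on $S_1(B_7)$, with mass $\eps\mu_1>0$, and nonpositive on $S_2(B_7)$, with mass $-\eps\mu_1$. This proves (ii) and (iii). \qed

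\section{Wild uniformly rotating solutions}\label{s6}

We prove Theorem \ref{thm2}. The relative velocity $\bu_0=\bv_0+\Omega x^\perp$ is a Lipschitz circular field that vanishes at the origin. Let $\chi\in C_c^\infty(B_2)$ be radial and equal to $1$ in $B_1$, and put
\[
\bu_r=\big(1-\chi(x/r)\big)\bu_0 .
\]
Like every circular field $U(|x|)x^\perp/|x|$, this is a stationary weak solution, with $p'=U^2/|x|$. It vanishes in $B_r$, and $\|\bu_r-\bu_0\|_{C^\alpha}\le Cr^{1-\alpha}$. Fix $r<\epsilon/2$ so that this norm is less than $\epsilon/2$.

Equation \eqref{euler} is invariant under dilations, and under multiplication of the velocity by a constant. So Theorem \ref{thm1} gives a wild solution $\bu_*$, supported in $B_r$, with $\|\bu_*\|_{C^\alpha}<\epsilon/2$. The supports of $\bu_r$ and $\bu_*$ are disjoint, so their sum is a wild stationary weak solution. Hence
\[
\bv=\bu_r+\bu_*-\Omega x^\perp
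\]
is a uniformly rotating weak solution with angular velocity $\Omega$. It equals $\bv_0$ for $|x|\ge\epsilon$, and $\|\bv-\bv_0\|_{C^\alpha}<\epsilon$.

Finally, consider the set of points near which the vorticity of $\bv$ is not a bounded function. It lies in a rescaled copy of $Z$, so it contains no circle. It also contains the support of the energy defect, because \eqref{bern} holds wherever the vorticity is bounded. So it has more than one point. Such a set is not invariant under the rotations about any point, and the vorticity is therefore not radial. \qed

\end{document}
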